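\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}

\title[Singularities of surfaces are modeled on solitons]{Every Singularity of Mean Curvature Flow of Surfaces is Modeled on a Soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that at every singular point of the mean curvature flow of a closed immersed surface, in any codimension, some sequence of blow-ups converges smoothly to a nonflat shrinker, translator or minimal surface. If neither of the last two occurs, then every tangent flow is smooth and nonflat, and the convergence to it is smooth. In particular, every finite-time singularity of symplectic mean curvature flow has a nonflat translator or minimal surface as a blow-up limit.
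\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth family of closed immersed surfaces $M_t\subset\R^N$, $t\in[0,T)$, moves by mean curvature if $(\partial_tx)^\perp=H$, where $H$ is the mean curvature vector. Its singularities are expected to look like solitons, that is, like solutions of
\[
H=-\tfrac12x^\perp\quad\text{(shrinkers)}\qquad\text{or}\qquad H=v^\perp\quad\text{(translators)}.
\]
We allow $v=0$, and use the term \emph{steady soliton} for translators and minimal surfaces together.

A point $x_0$ is \emph{singular} if the second fundamental form $A$ is unbounded in every neighborhood of $(x_0,T)$. A \emph{blow-up sequence} at $x_0$ is a sequence
\begin{equation}\label{blowup}
M^j_t=\lambda_j\big(M_{t_j+\lambda_j^{-2}t}-x_j\big),\qquad \lambda_j\to\infty,\quad (x_j,t_j)\to(x_0,T).
\end{equation}
If the flows $M^j$ are eventually defined and have uniformly bounded curvature on each compact subset of $\R^N\times(-\infty,0)$, then a subsequence converges smoothly to a properly immersed flow, possibly disconnected or multiply covered. We call such a limit a \emph{singularity model} at $x_0$. Our main results are the following.

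\begin{thm}\label{main}
At every singular point of the mean curvature flow of a closed immersed surface, in $\R^N$ or in a closed Riemannian manifold, there is a singularity model which is a nonflat shrinker, translator or minimal surface.
\end{thm}

\begin{thm}\label{dichotomy}
In the setting of Theorem \ref{main}, suppose that no singularity model at the singular point $x_0$ is a nonflat steady soliton. Then every tangent flow at $(x_0,T)$ is a smooth, nonflat, properly immersed shrinker, and the rescaled flows converge to it smoothly.
\end{thm}

Thus a tangent flow which is a union of planes, or has a branch point, or is not a smooth limit, always conceals a steady soliton. We give two consequences.

\begin{cor}\label{typeII}
Suppose that $(T-t)|A|^2$ is unbounded in every neighborhood of $(x_0,T)$. Then some singularity model at $x_0$ is a nonflat steady soliton, or is a shrinker $\Gamma\times\R$ where $\Gamma$ has a closed component.
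\end{cor}

\begin{cor}\label{symplectic}
At every finite-time singular point of the mean curvature flow of a closed symplectic surface in a closed K\"ahler--Einstein surface, there is a singularity model which is a nonflat translator or minimal surface.
\end{cor}

We do not know whether the last alternative in Corollary \ref{typeII} can be removed.

Translators are studied largely because they are expected to model singularities. This motivates Khan's work \cite{K} on translators with finite total curvature, which are now known to be planes in $\R^3$ and $\R^4$ \cite{HLSZ} (the embedded case in $\R^3$ is due to Lynch and Tinaglia). Our results address the expectation itself. Combined with \cite{HLSZ} and the Gauss--Bonnet theorem, they also show that in $\R^3$ and $\R^4$ a bound on $\int_{M_t}|H|^2$ forces the model in Theorem \ref{main} to be a shrinker or a minimal surface.

A smooth nonflat soliton model was known to exist for Type I singularities \cite{Hu}, for curves \cite{Al}, for mean convex hypersurfaces \cite{HS}, and for embedded surfaces in $\R^3$ \cite{BK}. In the mean convex case translators come from Hamilton's Harnack inequality \cite{Ha}, which requires convexity. In the Lagrangian setting, Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} recognize translators from a blow-down made of two planes. For general surfaces, Ilmanen \cite{I} showed that tangent flows are branched shrinkers. Recently, \cite{X} showed that the curvature lost on selected slices of the parabolic rescalings is carried by minimal surfaces. However, the rescalings may converge to planes without losing any curvature, just as the blow-downs of a grim reaper cylinder do. For symplectic surfaces, Type I singularities were excluded in \cite{CL,Wa1}, and Han and Li \cite{HL} conjectured that the blow-ups are minimal rather than translating.

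The proof shows that, in the absence of steady solitons, a point whose tangent flow consists of $m$ planes is regular. We argue by induction on $m$. In \S3 we show that a slice with a definite amount of curvature must be far from translating with any velocity. As a result, curvature and tilt cannot be localized with respect to the weight $e^{x\cdot e-t}$. Detecting travelling fronts by exponentially weighted energies is an idea taken from Gallay and Risler \cite{GR}.

In \S4 we prove a \L ojasiewicz inequality near a union of planes with almost optimal constant, using a Gaussian version of Simon's monotonicity identity \cite{S}. In \S5 we turn a counterexample into a nonflat ancient flow in which curvature travels at bounded speed. The optimal constant leaves too little dissipation for a concentration of curvature to cross the parabolic region, so the flow is smooth and polynomially flat there.

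Finally, in \S6 we maximize the curvature and tilt of this ancient flow against a Gaussian weight. The heat equation rules out a maximum in the smooth region. Elsewhere the Gaussian looks like an exponential, and \S3 rules out a maximum there too.

\section{Preliminaries}

We work in $\R^N$ until the end of \S6. We fix $x_0$, and pass to a double cover to make the surface oriented. Its tangent plane is a unit $2$-vector $\Pi$, with $|\nabla\Pi|=|A|$. For $X=(x,t)$ we write $Q_r(X)=\bar B_r(x)\times[t-r^2,t]$. We put $\rho=(4\pi)^{-1}e^{-|x|^2/4}$ and $F(\mu)=\int\rho\,d\mu$. The \emph{entropy} of a flow is the supremum of $F$ over all translates and dilates of its slices.

We use the following facts, which hold uniformly for all rescalings of the flow.

\begin{itemize}
\item[(I1)] \cite[(7), (8)]{I} Every slice has area at most $\Lambda r^2$ in each ball of radius $r$, and $\iint_{Q_r}|H|^2\le Cr^2$.
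\item[(I2)] \cite[Theorem 3]{I} Every slice satisfies $\int_{B_r}|A|^2\le2\int_{B_{2r}}|H|^2+C$.
\item[(I3)] (Simon's lemma \cite{S}, in the immersed form \cite[Theorem 10]{I}.) Let $\Sigma_j$ be surfaces with the area bounds of (I1) and $\int_{\Sigma_j\cap B_{8r}}|A|^2\to0$. Then for some $r_j\in[2r,4r]$, the components of $\Sigma_j\cap B_{r_j}$ are embedded disks. Apart from interior disks of total diameter $o(1)$, each is a graph over a plane with $C^1$ norm $o(1)$.
\end{itemize}

\subsection{Blow-up limits}
We pass to subsequences without comment. In \eqref{blowup} we allow any $t_j$ with $\lambda_j^2(T-t_j)\to b\in(-\infty,\infty]$. The flows $M^j$ converge to a Brakke flow $\cM=(\mu_t)_{t<b}$, both slice by slice and as space-time varifolds. We call $\cM$, together with its sequence, a \emph{blow-up limit}. Its tangent flows are self-similar for $t<0$ \cite[Lemma 8]{I}.

The letter $\cP$ denotes a finite set of oriented planes with $\cP=-\cP$, and $d=\min_{P\in\cP}|\Pi-P|$. On $\R^N\times(-\infty,b)$ we have the limit measures
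\[
\alpha=\lim|A|^2d\mu^j_tdt,\qquad h=\lim|H|^2d\mu^j_tdt,\qquad\theta=\lim d^2d\mu^j_tdt.
\]
They satisfy $\alpha(Q_r)\le Cr^2$ and $\theta(Q_r)\le Cr^4$. For a smooth flow, a vector $v$ and a test function $g$,
\begin{equation}\label{transport}
\frac{d}{dt}\int g(x-tv)\,d\mu_t=\int\langle H-v^\perp,Dg-gH\rangle\,d\mu_t.
\end{equation}
Taking $v=0$ shows that $h=0$ on any open time interval on which $\cM$ is a static union of planes.

Given a sequence of blow-up limits, we can choose a member of very large index from each of their sequences. This \emph{diagonal sequence} is again a blow-up sequence, so limits and tangent flows of blow-up limits are blow-up limits. An entropy bound for the limits is preserved by this operation. By Huisken's monotonicity formula \cite{Hu}, it is also preserved when the $M^j$ are magnified further about points in a compact set.

For $X=(x,t)$ with $t\le b$, let $|A|(X)$ be the infimum, over space-time neighborhoods $U$ of $X$, of $\limsup_j\sup_{M^j\cap U}|A|$. We call $X$ \emph{regular} if $|A|(X)<\infty$. Near such a point the convergence is smooth. Let $\cC_m$ be the compact set of sums of $m$ planes through the origin, not necessarily distinct. We call $X$ \emph{planar of density $m$} if some tangent flow at $X$ is, for $t<0$, a static element of $\cC_m$.

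\begin{lem}\label{planar}
If a blow-up limit shrinks self-similarly, or translates, on an open time interval, then all its points in that interval are planar.
\end{lem}

\begin{proof}
A tangent flow at such a point is static and self-similar, so it is a static cone $\bC$. By (I1), (I2) and Fatou's lemma, $\bC$ is a limit of slices with $\int_{B_1}|A|^2$ bounded. The limit of their curvature measures is finite, so it is small on small annuli. Hence suitable dilates of these slices converge to $\bC$ and have $\int_{B_2\setminus B_{1/2}}|A|^2\to0$. By (I3), near the unit sphere $\bC$ is locally a sum of flat disks. Being a cone, it is a sum of planes.
\end{proof}

\begin{lem}\label{GB}
If a slice satisfies $\int_{B_2}|A|^2\le1$, then
\[
\int_{B_1}|A|^2\le C(\cP)\int_{B_2}\big(|H|^2+d^2\big).
\]
\end{lem}

\begin{proof}
For a closed curve $\gamma$ in the oriented Grassmannian, let $\mathrm{hol}(\gamma)\in(-\pi,\pi]$ be the holonomy of the tautological bundle. We claim that $|\mathrm{hol}(\gamma)|\le C\int_\gamma\dist(\cdot,\cP)$. Fix $c$ small compared with the distances between the points of $\cP$. If $\gamma$ has diameter at least $4c$, it contains an arc of length $c$ at distance at least $c$ from $\cP$, and the claim is trivial. Otherwise let $q$ be a point of $\gamma$ nearest to $\cP$. Then $\dist(\cdot,q)\le4\dist(\cdot,\cP)$ on $\gamma$, and the claim follows by integrating the curvature over the geodesic cone from $q$.

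Let $\chi$ be a cutoff for $B_1$ in $B_2$ and let $K$ be the Gauss curvature. For almost every $s>0$, the integral of $K$ over $\{\chi^2>s\}$ equals the sum of the boundary holonomies modulo $2\pi$. It has absolute value at most $1/2$, so it is bounded by $C\int_{\{\chi^2=s\}}|A|d$. The coarea formula gives
\[
\Big|\int K\chi^2\Big|\le C\int\chi|\nabla\chi||A|d.
\]
Now use $|A|^2=|H|^2-2K$ and absorb.
\end{proof}

Everything will follow from the next theorem.

\begin{thm}\label{regular}
Suppose that no singularity model at $x_0$ is a nonflat steady soliton. Then every planar point of every blow-up limit at $x_0$ is regular.
\end{thm}

A point of density $0$ is regular, since by monotonicity the $M^j$ avoid a neighborhood of it. \emph{Until Theorem \ref{regular} is proved, we assume its hypothesis, fix $m\ge1$, and assume that planar points of density less than $m$ are regular.} A diagonal sequence makes the last assumption uniform:

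\begin{itemize}
\item[(U)] If blow-up limits $\cM_n$ converge to a flow with a planar point $X$ of density less than $m$, then for large $n$ the function $|A|$ of $\cM_n$ is uniformly bounded in a fixed neighborhood of $X$.
\end{itemize}

\section{Flows That Almost Translate}

In this section all blow-up limits have entropy at most $m$. Our aim is the following growth estimate. Let $Z_r=\{|x|\le r,\ |t|\le r\}$.

\begin{prop}\label{growth}
Given $\cP$, there are $R_0,\delta>0$ with the following property. Let $e$ be a unit vector contained in every plane of $\cP$. For a blow-up limit of entropy at most $m$, put
\[
\omega=\exp(x\cdot e-t),\qquad Y(r)=\int_{Z_r}\omega\,d(\alpha+\theta).
\]
Then $Y(r+R_0)\ge(1+\delta)Y(r)$ whenever $r\ge1$ and $r+R_0<b$.
\end{prop}

The next lemma is the only place where the absence of steady solitons is used directly.

\begin{lem}\label{slice}
For every $\epsilon>0$ there is $R\ge4$ such that the following holds for every blow-up limit with entropy at most $m$ and $b>0$. For all large $j$, all $|v|\le1$ and all $t\in[-1,0]$,
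\[
\sup_{0<s\le R}\frac1s\int_{t-s}^t\int_{B_R}|H-v^\perp|^2\le\frac1R\quad\Longrightarrow\quad\int_{M^j_t\cap B_2}|A|^2\le\epsilon.
\]
\end{lem}

\begin{proof}
By passing to a diagonal sequence, it suffices to prove the following. Let $M^j$ be a blow-up sequence, defined up to and including time $0$, whose limit has entropy at most $m$. Suppose that for some $v$ and every $R$,
\begin{equation}\label{steady}
\sup_{0<s\le R}\frac1s\int_{-s}^0\int_{B_R}|H-v^\perp|^2\to0.
\end{equation}
Then $A\to0$ in $L^2_{loc}$ on the slices $M^j_0$.

By \eqref{transport}, the slices $M^j_t$ converge to translates $V+tv$ of a fixed measure $V$, for all $t\le0$. By Lemma \ref{planar}, all points with $t<0$ are planar, of density at most $m$. If one of them has density $m$, then equality holds in the monotonicity formula, the flow coincides in the past with its tangent flow there, and $V$ is a union of planes. Otherwise all these points are regular. The limit is then a singularity model and a steady soliton, so again $V$ is a finite union of planes.

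By \eqref{steady}, $H-v^\perp\to0$ in $L^2_{loc}$ on $M^j_0$. By Allard's compactness theorem $M^j_0\to V$ as varifolds, and $v^\perp=H=0$ on $V$. Let $\cP$ consist of the directions of the planes of $V$. Then $H$ and $d$ tend to $0$ in $L^2_{loc}$ on $M^j_0$. By Lemma \ref{GB},
\begin{equation}\label{noconc}
\int_{M^j_0\cap B_r(y)}|A|^2\le1\ \text{ for all large }j\quad\Longrightarrow\quad\int_{M^j_0\cap B_{r/2}(y)}|A|^2\to0.
\end{equation}

It remains to exclude balls $B_{r_j}(y_j)$, with $y_j$ bounded and $r_j\to0$, in which $M^j_0$ has $\int|A|^2\ge1$. If a ball of half the radius centered in $\bar B_{r_j}(y_j)$ has the same property, pass to it. This process stops because $M^j_0$ is smooth. Rescale the last ball to $B_1$. The quantity in \eqref{steady} is scale invariant, so the new sequence satisfies \eqref{steady} with $v=0$. For it, \eqref{noconc} applies to all balls of radius $1/2$ centered in $\bar B_1$. Thus $\int_{B_1}|A|^2\to0$, a contradiction.
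\end{proof}

Let $a_j(t)=\int_{M^j_t\cap B_2}|A|^2$ and $E_j=\{t\in[-1,0]:a_j(t)>\epsilon\}$. Lemma \ref{slice} and the weak type maximal inequality give $|E_j|\le CR\iint_{Q_R}|H-v^\perp|^2$. By (I2), $a_j\le C+4\int_{B_4}|H-v^\perp|^2$. Hence, for large $j$,
\begin{equation}\label{badtimes}
\int_{E_j}a_j\,dt\le C_\epsilon\iint_{Q_R}|H-v^\perp|^2.
\end{equation}
Taking $v=0$, rescaling and enlarging $R=R(\epsilon)$, we obtain
\begin{equation}\label{alphah}
\alpha(Q_r(X))\le\epsilon r^2+C_\epsilon\,h(Q_{Rr}(X))\qquad\text{whenever }t<b.
\end{equation}

\begin{lem}\label{cost}
There is $L\geq 1$ such that the following holds for $t<b$. If $|A|\le1/s$ on $Q_r(X)$ and $|A|(X)>1/(4r)$, then there are $X'\in Q_r(X)$ and $\sigma\in[s,4r]$ with $h(Q_{L\sigma}(X'))\ge\sigma^2/L$.
\end{lem}

\begin{proof}
Start with $X'=X$ and $\sigma=1/|A|(X')$. If $|A|>2/\sigma$ somewhere in $Q_{\sigma/16}(X')$, move $X'$ there and repeat. We end with $\sigma\in[s,4r]$ and $|A|\le2/\sigma$ on $Q_{\sigma/16}(X')\subset Q_r(X)$. Interior estimates give $\alpha(Q_\sigma(X'))\ge c\sigma^2$. Now apply \eqref{alphah} with $\epsilon=c/2$.
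\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
We compute on $M^j$. Put $\psi=e^\perp$ and $\phi=H-\psi$. Then $|\psi|\le\min(1,Cd)$ and $|\nabla^\perp\psi|\le|A|$, and
\begin{equation}\label{divomega}
\divg(\omega e^\top)=\omega(1+\langle\phi,\psi\rangle).
\end{equation}
Let $\chi$ be a cutoff, equal to $1$ near $Z_r$ and supported in $Z_{r+1}$, with derivatives bounded independently of $r$. We write $\simeq$ for equality up to $C\int\omega(|A|^2+d^2)$, the integral being taken over the support of the derivatives of $\chi$.

\textbf{Step 1.} In the moving frame $x-te$, the weight $\omega$ is independent of time and the normal velocity is $\xi=\phi$. On normal fields let
\[
\cL=\Delta^\perp+\nabla^\perp_{e^\top}+\sum_{i,k}\langle A_{ik},\cdot\rangle A_{ik}.
\]
This operator is symmetric with respect to $\omega\,d\mu$. The standard variation formulas and the Codazzi equation give
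\begin{gather*}
(\partial_t\phi)^\perp=\cL\xi,\qquad(\partial_t\psi)^\perp=-\nabla^\perp_{e^\top}\xi,\\
\partial_t(\omega\,d\mu)=-\langle\phi,\xi\rangle\,\omega\,d\mu,\qquad\cL\psi=-\nabla^\perp_{e^\top}\phi.
\end{gather*}
We move $\cL$ onto $\psi$ and then use \eqref{divomega}:
\begin{align}
\frac d{dt}\int\chi\langle\phi,\psi\rangle\omega
&\simeq\int\chi\Big(\langle\cL\xi,\psi\rangle-\langle\phi,\nabla^\perp_{e^\top}\xi\rangle-\langle\phi,\xi\rangle\langle\phi,\psi\rangle\Big)\omega\notag\\
&\simeq-\int\chi\Big(\nabla_{e^\top}\langle\phi,\xi\rangle+\langle\phi,\xi\rangle\langle\phi,\psi\rangle\Big)\omega
\simeq\int\chi\langle\phi,\xi\rangle\omega.\label{virial}
\end{align}
The discarded integrands are bounded by $C\omega|\phi|(|\psi|+|\phi|+|A|)$. Integrating in time gives
\begin{equation}\label{step1}
\limsup_j\iint_{Z_r}\omega|\phi|^2\le C\big(Y(r+1)-Y(r)\big).
\end{equation}

\textbf{Step 2.} Write each $P\in\cP$ as $e\wedge e_P$ with $e_P\perp e$. Let $J$ be rotation by $\pi/2$ in the tangent plane. The tangent field $V_P=-J(e_P^\top)$ is a rotated gradient, so it is divergence free. It satisfies $V_P\cdot e=\langle\Pi,P\rangle$ and $V_P=e^\top+O(|\Pi-P|^2)$.

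For a small $c>0$, choose cutoffs $\zeta_P(\Pi)$ with disjoint supports, equal to $1$ for $|\Pi-P|\le c$ and to $0$ for $|\Pi-P|\ge2c$. Let $U=\{d>c\}$ and $V=e^\top-\sum_P\zeta_PV_P$. Then $|V|\le Cd^2$ and
\[
\divg(\omega V)=\omega\Big(1-\sum_P\zeta_P\langle\Pi,P\rangle+\langle\phi,\psi\rangle+O(|A|1_U)\Big).
\]
Here $1-\sum\zeta_P\langle\Pi,P\rangle\ge d^2/C$ and $|\langle\phi,\psi\rangle|\le C|\phi|d$. Integrating against $\chi$ on a slice, we get
\begin{equation}\label{step2}
\int\chi\omega d^2\le C\int\chi\omega\big(|\phi|^2+|A|1_U\big)+C\int|D\chi|\omega d^2.
\end{equation}

\textbf{Step 3.} Let $\epsilon\le1$. Apply the Michael--Simon inequality \cite{MS} to the product of a spatial cutoff and a cutoff function of $d$. On every slice this gives
\[
\mu(U\cap B_1)^{1/2}\le C\int_{B_2\cap\{d>c/2\}}(1+|A|)\le C\int_{B_2}(d^2+|A|^2).
\]
At times with $a_j(t)\le\epsilon$ we use this estimate with the Cauchy--Schwarz inequality, and Lemma \ref{GB}. At the other times we use \eqref{badtimes} with $v=e$. For large $j$ we find
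\begin{align*}
\iint_{Q_1}|A|1_U&\le C\sqrt\epsilon\iint_{Q_2}(|A|^2+d^2)+C_\epsilon\iint_{Q_R}|\phi|^2,\\
\iint_{Q_1}|A|^2&\le C\iint_{Q_2}d^2+C_\epsilon\iint_{Q_R}|\phi|^2,
\end{align*}
where $C$ does not depend on $\epsilon$. The same holds for translates of these cylinders, and $\omega$ varies by a bounded factor on each. Sum the second estimate over a cover of $Z_r$ with bounded overlap. Then apply in turn \eqref{step2}, the first estimate and \eqref{step1}, on slightly larger boxes. For some $R_0=R_0(\epsilon)$ this gives
\[
Y(r)\le C\sqrt\epsilon\,Y(r+R_0)+C_\epsilon\big(Y(r+R_0)-Y(r)\big).
\]
Fix $\epsilon$ with $C\sqrt\epsilon\le1/2$. Then $(C_\epsilon+1)Y(r)\le(C_\epsilon+\frac12)Y(r+R_0)$.
\end{proof}

\section{Uniqueness of the Blow-Down}

In this section we show that a flow which is once close to $\cC_m$ has a unique blow-down, and we find the rate of convergence. On measures with the area bounds of (I1), weak convergence is metrized by
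\[
\bd(\mu,\mu')=\sup\Big\{\int g\rho\,d(\mu-\mu'):\ |g|\le1,\ |Dg|\le1\Big\}.
\]
Let $\tilde\mu_s$ be the slice $\mu_{-e^s}$ dilated by $e^{-s/2}$.

\begin{prop}\label{blowdown}
There is $\eta_1>0$ with the following property. Suppose that a blow-up limit has entropy at most $m$, and that $\bd(\tilde\mu_{s_0},\cC_m)<\eta_1$ for some $s_0$. Then there is $\bC\in\cC_m$ such that for $s\ge s_0$,
\[
m-F(\tilde\mu_s)\le Ce^{-0.99s},\qquad\bd(\tilde\mu_s,\bC)\le Ce^{-0.49s}.
\]
\end{prop}

The main tool is an inequality for a single surface. In this section $\phi=H+x^\perp/2$ and $\cD=\int|\phi|^2\rho$.

\begin{lem}\label{loj}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds. Let $\Sigma$ be a closed immersed surface with the area bounds of (I1), with $\bd(\Sigma,\cC_m)<\delta$ and $\int_{B_{1/\delta}}|A|^2<\delta$. Then
\[
m-F(\Sigma)\le(1+\epsilon)\cD,\qquad\int\frac{|x^\perp|^2}{(1+|x|)^4}\rho\le C\big(\cD+|m-F(\Sigma)|\big).
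\]
\end{lem}

\begin{proof}
We first fix a large radius $\ell$ and then take $\delta$ small. The letter $\kappa$ denotes quantities that become arbitrarily small in this way. By (I3), $\Sigma\cap B_{\ell+2}$ is the union of $m$ separate pieces $\Sigma_i$, each close as a varifold to a plane $P_i$ through the origin. The disk containing $\Sigma_i$ projects to $P_i$ with degree $\pm1$. So there is a point $p_i\in\Sigma_i\cap P_i^\perp$, and $p_i\to0$ as $\delta\to0$.

Let $r=|x|$ and $n=2x^\perp/r^2$. A direct computation shows that the field $V=2\rho x/r^2$ satisfies
\[
\divg_\Sigma V+H\cdot V=\rho\big(-1+|n|^2+\phi\cdot n\big).
\]
Its flux out of the origin is $1$ on a sheet through the origin. Let $\zeta(r)$ be a cutoff for $B_\ell$ in $B_{\ell+1}$, and put $k=(\zeta-2\zeta'/r)\rho$ and $w=-r\zeta'\rho/2$. A subscript $p$ means that $x$ is replaced by $x-p$; for instance $\phi_p=\phi-p^\perp/2$. We apply the first variation formula to $\zeta_pV_p$ on $\Sigma_i$, with $p=p_i$, and to $(1-\zeta)V$ on $\Sigma$:
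\begin{align}
\int_{\Sigma_i}k_p&=1+\int_{\Sigma_i}\zeta_p\rho_p\big(|n_p|^2+\phi_p\cdot n_p\big)+\int_{\Sigma_i}w_p|n_p|^2,\label{inner}\\
\int_\Sigma(\rho-k)&=\int_\Sigma(1-\zeta)\rho\big(|n|^2+\phi\cdot n\big)-\int_\Sigma w|n|^2.\label{outer}
\end{align}
Define
\[
G=\sum_i\int_{\Sigma_i}\big(\zeta_{p_i}\rho_{p_i}|n_{p_i}|^2+\zeta\rho|\phi_{p_i}|^2\big)+\int_\Sigma(1-\zeta)\rho|n|^2.
\]
Let $O$ be the annulus $\{\ell-1<r<\ell+2\}$. We have $p_i^\perp=2(\phi-\phi_{p_i})$, and $p_i^\perp$ is close to $p_i$ on most of $\Sigma_i$. Also $|x^\perp|\le|p|+|x-p|^2|n_p|/2$. Therefore, with $C$ independent of $\ell$,
\begin{equation}\label{control}
\sum_i|p_i|^2+\int_O\rho|n|^2+\int\frac{|x^\perp|^2}{(1+|x|)^4}\rho\le C(\cD+G).
\end{equation}

To move the center from $p=p_i$ to $0$, use $\int Dk=\int((Dk)^\perp-kH)$:
\begin{equation}\label{shift}
\int_{\Sigma_i}(k-k_p)=\int_0^1\int_{\Sigma_i}p\cdot\Big(-k\phi+\Big(\frac{k'}r+\frac k2\Big)x^\perp\Big)_{sp}\,ds.
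\end{equation}
Note that $-\int_0^1p\cdot\phi_{sp}\,ds=|\phi_p|^2-|\phi|^2$ at every point.

We now add \eqref{inner}, \eqref{outer} and \eqref{shift}, using $|n|^2+\phi\cdot n\ge\frac12|n|^2-\frac12|\phi|^2$. There are two kinds of error. First, we recenter at $0$ all weights except that of $\zeta_p\rho_p|n_p|^2$. By \eqref{control} this costs $C(\ell)\max|p_i|(\cD+G)$. Second, the functions $w$, $k-\zeta\rho$ and $k'/r+k/2$ are supported in $O$, where the first is $O(\ell\rho)$ and the others are $O(\rho)$. The terms $\pm\int w|n|^2$ cancel, and the remaining terms containing these functions are bounded by
\[
C\ell^2\sum_i\int_{\Sigma_i\cap O}\rho|p_i|\big(|p_i|+|\phi|+|n|\big)\le C\ell^2\Big(\int_O\rho\Big)^{1/2}(\cD+G).
\]
Both errors are at most $\kappa(\cD+G)$. Thus $F(\Sigma)\ge m-\cD+\frac12G-\kappa(\cD+G)$. Together with \eqref{control}, this proves both assertions.
\end{proof}

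\begin{proof}[Proof of Proposition \ref{blowdown}]
The rescaled slices of $M^j$ satisfy
\begin{equation}\label{move}
\frac d{ds}\int g\rho\,d\tilde\mu^j_s=\int\big(g|\phi|^2-Dg\cdot\phi\big)\rho\,d\tilde\mu^j_s.
\end{equation}
Hence $a(s)=m-F(\tilde\mu_s)$ is nonnegative and nonincreasing, and
\begin{equation}\label{length}
\bd(\tilde\mu_{s'},\tilde\mu_s)\le C\sqrt{a(s)}\qquad\text{for }s'\in[s,s+1].
\end{equation}

Let $\epsilon=10^{-3}$. We claim that there is $\eta_2>0$ such that, if $\bd(\tilde\mu_s,\cC_m)<\eta_2$, then for large $j$ Lemma \ref{loj} applies to $\tilde\mu^j_{s'}$ for all $s'\in[s,s+1]$ outside a set of measure $\epsilon$. If not, rescale so that $s=0$ and take a diagonal sequence of counterexamples, with $\tilde\mu^j_0$ converging to an element of $\cC_m$. By the entropy bound the dissipation on any interval $[0,s']$ tends to $0$. So by \eqref{move} the $\tilde\mu^j_{s'}$ converge to the same cone, locally uniformly in $s'\ge0$. For $t<-1$ we then have $h=0$, and $\alpha=0$ by \eqref{alphah}. This is a contradiction.

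Apply Lemma \ref{loj} and \eqref{move} with $g=1$, and let $j\to\infty$. Whenever $\bd(\tilde\mu_s,\cC_m)<\eta_2$, we get
\[
a(s+1)\le e^{-(1-\epsilon)/(1+\epsilon)}a(s)\le e^{-0.99}a(s).
\]
Since $a(s_0)\le\eta_1$, induction and \eqref{length} show that the flow stays within $C\sqrt{\eta_1}<\eta_2$ of $\cC_m$ if $\eta_1$ is small. Thus $\tilde\mu_s$ converges at the stated rates to a measure $\bC$ with $F(\bC)=m$.

Finally, $\bC$ is a limit of slices to which Lemma \ref{loj} applies and for which $\cD\to0$. By the second assertion of that lemma, $x^\perp=0$ and $H=0$ on $\bC$. So $\bC$ is a stationary cone, and Lemma \ref{planar} shows that $\bC\in\cC_m$.
\end{proof}

\section{Strong Asymptotics of an Ancient Flow}

From now on we suppose, for contradiction, that some planar point of density $m$ is not regular. We first select a scale below which curvature cannot appear suddenly.

\begin{lem}\label{ancient}
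There are $\eta\in(0,\frac12)$, a blow-up limit $\cM$ satisfying the hypotheses of Proposition \ref{blowdown}, and a time $t_*\le b$, such that:
\begin{itemize}
\item[(a)] $|A|>1/2$ somewhere on $M^j_{t_*}\cap B_2$, for every $j$;
\item[(b)] for $(x,t)$ in any compact subset of $\{t\le t_*\}$ and for all large $j$,
\[
\int_{t-2}^{t-1}\int_{B_{1/\eta}(x)}|A|^2\le\eta\quad\Longrightarrow\quad|A|\le1\ \text{ on }M^j_t\cap B_1(x).
\]
\end{itemize}
\end{lem}

\begin{proof}
Say that a smooth flow has an \emph{$\eta$-jump} at $(x,t)$ of scale $r$ if
\[
\int_{t-2r^2}^{t-r^2}\int_{B_{r/\eta}(x)}|A|^2\le\eta r^2\qquad\text{and}\qquad\sup_{M_t\cap B_r(x)}|A|>1/r.
\]
We claim that $\eta$ can be fixed so that the following holds. If each $M^j$ has an $\eta$-jump at $(0,0)$ of scale $1$, and the limit has entropy at most $m$, then some dilate of $\mu_{-3/2}$ is within $\eta_1$ of $\cC_m$.

Otherwise take counterexamples with $\eta\to0$ and a diagonal sequence. Its limit has $\alpha=0$ for $-2<t<-1$. By \eqref{transport} and (I3), on that interval it is a static union of $m'\le m$ affine planes. If $m'=m$, its dilates by small factors approach $\cC_m$, which contradicts the choice of the counterexamples. Suppose that $m'<m$. By (U) and compactness, there is $c>0$ such that any blow-up limit which is a static union of fewer than $m$ planes on $(t-\frac12,t)$ has $|A|\le1/c$ at all times in $[t-c,\min(t+c,b)]$. By the maximum principle it stays flat for these times. Iterating, we find that $A\to0$ locally uniformly on the slices at time $0$. This contradicts the jump and proves the claim.

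Now take a planar tangent flow of density $m$ at the point which is not regular. It has entropy $m$. We can choose its sequence $M^j$ so that $|A|\to\infty$ along points $X_j\to(0,0)$. By \eqref{alphah}, $\alpha=0$ for $t<0$. Hence $M^j$ has an $\eta$-jump at $X_j$ of some scale $r_j\to0$.

Given a jump of scale $r$, pass to a jump of scale $r/2$ if there is one which is no later and lies within parabolic distance $r/\sqrt{r_j}$. This process stops by smoothness, and the total displacement is at most $2\sqrt{r_j}$. Rescale so that the last jump is at the origin and has scale $2$. The new sequence satisfies (a) and (b) with $t_*=0$, and its limit has entropy at most $m$. By the claim, Proposition \ref{blowdown} applies after a translation of time.
\end{proof}

We fix this flow $\cM$. Let $\bC$ be its blow-down, and let $\cP$ consist of the planes of $\bC$ with both orientations. Property (b) implies that for $t<t_*$,
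\begin{equation}\label{P}
\alpha\big(\bar B_{1/\eta}(x)\times[t-2,t-1]\big)<\eta\quad\Longrightarrow\quad|A|(x,t)\le1.
\end{equation}
It follows that curvature travels at bounded speed.

\begin{lem}\label{speed}
There is $C_0$ such that the following holds for $r\ge C_0$ and $t<t_*$. If $|A|\le1/(4r)$ on $B_{C_0r^2}(x)\times[t-r^2-2,t-r^2]$, then $|A|\le1/r$ on $Q_r(x,t)$.
\end{lem}

\begin{proof}
Translate so that $x=0$ and $t=r^2$. Write $\langle y\rangle=\sqrt{1+|y|^2}$. Where the flow is regular, $u=|A|^2$ satisfies $(\partial_t-\Delta)u\le3u^2$. Let $\beta(s)=(16r^2-7s)^{-1}$, so that $\beta'=7\beta^2$. We prove by induction on the integer $k$ that
\begin{equation}\label{barrier}
u\le\beta(k)+e^{\langle y\rangle-z_k}\qquad\text{on }\{\langle y\rangle\le z_k\}\times[k-2,k],
\end{equation}
where $z_k=C_0r^2-(C_1+11)k$ and only times up to $r^2$ are considered.

The case $k=0$ is the hypothesis. Assume \eqref{barrier}. If $C_1$ and $r$ are large, then \eqref{P} gives $u\le1$ on $\{\langle y\rangle\le z_k-C_1\}\times[k,k+1]$. On this region compare $u$ with $\beta(s)+g$, where
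\[
g=\exp\big(\langle y\rangle-z_k+C_1+11(s-k)\big).
\]
We have $u<\beta+g$ on the parabolic boundary. At a first point of contact $g\le1$, so
\[
(\partial_t-\Delta)u\le6\beta^2+6g<7\beta^2+7g\le(\partial_t-\Delta)(\beta+g),
\]
which is impossible. This proves \eqref{barrier} for $k+1$. For large $C_0$ we conclude that $u\le\frac1{8r^2}+e^{-r^2}\le r^{-2}$ on $Q_r$.
\end{proof}

\begin{prop}\label{asymptotics}
Let $\gamma=1/100$. If $|t|$ is large, $t<0$ and $|x|^2\le\gamma|t|\log|t|$, then $\cM$ is regular at $(x,t)$, and there
\[
|t||A|^2+d^2\le|t|^{-\gamma}.
\]
\end{prop}

\begin{proof}
Let $R$ be large. We prove the estimate at time $-R^2$ by working in
\[
\Omega=\{|x|^2\le4\gamma R^2\log R,\ R^2/2\le-t\le2R^2\}.
\]
Each step below moves us inside $\Omega$ by a parabolic distance $o(R)$, which is harmless. Let $\nu=\lim|H+x^\perp/2|t||^2d\mu^j_tdt$. Huisken's formula and Proposition \ref{blowdown} give
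\begin{equation}\label{budget}
\nu(\Omega)\le CR^{2+2\gamma}R^{-1.98}\le R^{1/10}.
\end{equation}
For a cylinder $Q_\sigma\subset\Omega$ we have
\begin{equation}\label{hnu}
h(Q_\sigma)\le2\nu(Q_\sigma)+C\sigma^4R^{-2}\log R.
\end{equation}

\textbf{Step 1.} Let $r=R^{1/4}$, and call $X$ \emph{bad} if $|A|(X)>1/(4r)$. For $\sigma=O(r)$ the last term in \eqref{hnu} is $o(1)$. We make two observations about a bad point $X=(x,t)$.

First, $\nu(Q_{Cr}(X))\ge c$ for fixed $C,c>0$. Otherwise $h(Q_{Cr}(X))$ is small, so \eqref{alphah} and \eqref{P} give $|A|\le1$ on $Q_r(X)$. This contradicts Lemma \ref{cost} with $s=1$.

Second, there is a bad point in $B_{C_0r^2}(x)\times[t-r^2-2,t-r^2]$. Otherwise Lemma \ref{speed} and Lemma \ref{cost} with $s=r$ give $h(Q_{Cr}(X))\ge R^{1/2}/L$, contrary to \eqref{budget} and \eqref{hnu}.

A bad point therefore starts a chain of $\lfloor R^{1/4}\rfloor$ bad points whose times differ by at least $r^2$. The chain stays within distance $CR^{3/4}$ of its start, and its cylinders $Q_{Cr}$ have bounded overlap. Hence $\nu(\Omega)\ge cR^{1/4}$, contradicting \eqref{budget}. So $|A|\le R^{-1/4}$.

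\textbf{Step 2.} Suppose that $|A|>R^{\gamma-1}$ at some point. Lemma \ref{cost}, applied with radius $R^{1-\gamma}$, gives $\sigma\in[R^{1/4},4R^{1-\gamma}]$ with
\[
\sigma^2/L\le2R^{1/10}+C\sigma^4R^{-2}\log R.
\]
This is impossible for large $R$.

\textbf{Step 3.} Dilate the slice at time $-R^2$ by $1/R$. By Step 2 and interior estimates, $|A|\le R^\gamma$ and $|\nabla A|\le CR^{2\gamma}$ in our region, where also $\rho\ge cR^{-\gamma}$. By Proposition \ref{blowdown},
\[
\int\min(1,\dist(\cdot,\bC))\rho\le CR^{-0.98}.
\]
A point at distance at least $R^{-1/4}$ from $\bC$ would contribute $cR^{-3/4-\gamma}$ to this integral, so there is no such point. Consequently, at each point the flat tangent disk of radius $R^{-1/8}$ lies within $CR^{-1/4+\gamma}$ of $\bC$. A convex part of this disk, with at least $1/m$ of its area, is that close to a single plane of $\bC$. Thus $d\le CR^{-1/8+\gamma}$. Interpolating with $|\nabla^2\Pi|\le CR^{2\gamma}$ gives $|A|\le CR^{-1/16+2\gamma}$. Hence $|A|^2+d^2\le R^{-2\gamma}$ for large $R$.
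\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{regular}]
We show that the flow $\cM$ of Lemma \ref{ancient} is flat. Let $t_0$ be very negative. For $X=(x,t)$ with $t<t_0$, define
\begin{gather*}
\tau=t_0-t,\qquad s=\min\big(\sqrt\tau,\,2\tau/|x|\big),\qquad W(X)=\tau^{\gamma/16}e^{-|x|^2/4\tau},\\
E(X)=s^{-2}\alpha(Q_s(X))+s^{-4}\theta(Q_s(X)).
\end{gather*}
The function $E$ is bounded. So is $WE$. This is clear where $\tau\le|t_0|$ or $|x|^2\ge\frac\gamma4\tau\log\tau$, and elsewhere $E\le C\tau^{-\gamma}$ by Proposition \ref{asymptotics}.

We claim that $E\equiv0$ for some $t_0$. If not, take a sequence of times $t_0\to-\infty$, and for each a point $X_n=(x_n,t_n)$ with
\begin{equation}\label{max}
WE\le2W(X_n)E(X_n)\ \text{ everywhere},\qquad\sigma_n^2:=E(X_n)>0.
\end{equation}
Let $\cM_n$ be $\cM$ recentered at $X_n$ and dilated by $1/s_n$, where $s_n=s(X_n)$. Let $k_n=|x_n|/\sqrt{\tau_n}$. If $k_n\to\infty$, then $s_n^2/\tau_n=4/k_n^2$. In this case, expanding at $X=(x_n+s_ny,t_n+s_n^2t')$ gives, locally uniformly in $(y,t')$,
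\begin{equation}\label{exponential}
\frac{s(X)}{s_n}\to1,\qquad\frac{W(X)}{W(X_n)}\to\exp(y\cdot e-t'),\qquad e=-\lim\frac{x_n}{|x_n|}.
\end{equation}
Let $S$ be the intersection of the planes of $\bC$. There are two cases.

\textbf{Case 1:} $\dist(x_n,S)+\sqrt{|t_n|}=o(|x_n|)$. Then $k_n\to\infty$ and $e\in S$, so Proposition \ref{growth} applies to $\cM_n$. By \eqref{max} and \eqref{exponential}, each cylinder $Q_{1/2}$ in a fixed compact set has $\int\omega\,d(\alpha+\theta)\le C\sigma_n^2$ for large $n$. So for every fixed $r$ and all large $n$,
\[
Y(r)\le Cr^{N+1}\sigma_n^2,\qquad Y(1)\ge c\sigma_n^2,
\]
with $C,c$ independent of $r$. For large $r$ this contradicts the exponential growth of $Y$.

\textbf{Case 2:} $\dist(x_n,S)+\sqrt{|t_n|}\ge c|x_n|$. We first check that $\cM_n$ converges smoothly on compact subsets of $\{t'\le0\}$ to static planes with directions in $\cP$. If $|x_n|\le C\sqrt{|t_n|}$, this follows from Proposition \ref{asymptotics}. Otherwise blow $\cM$ down by $|x_n|$. Then $X_n$ converges to a point $(x,0)$ with $x\notin S$, which is planar of density less than $m$. By (U), the convergence to $\bC$ is smooth near that point, up to time $0$. Since $s_n=o(|x_n|)$, the assertion follows.

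On each sheet of $\cM_n$ put $w_n=(\Pi-P)/\sigma_n$, where $P\in\cP$ is nearest to $\Pi$. The Gauss map evolves by the harmonic map heat flow \cite{Wa2}, so
\[
|(\partial_t-\Delta)w_n|\le C|A||\nabla w_n|.
\]
Summing over the sheets, we have $\iint_{Q_1}(|\nabla w_n|^2+|w_n|^2)=1$. By \eqref{max} and parabolic estimates, $w_n$ and $\nabla w_n$ converge locally uniformly. The limit $w$ solves the heat equation on each limit plane, and is nonzero on at least one of them.

If $k_n\to\infty$, then \eqref{max} and \eqref{exponential} give $|w|\le C\exp((t'-y\cdot e)/2)$. Representing $w$ by the heat kernel from time $t'-a$ yields $|w(y,t')|\le C(y,t')e^{-a/4}$. Letting $a\to\infty$ gives $w=0$.

If $k_n$ is bounded, then \eqref{max} and interior estimates at the scale $s$ give
\[
|w|\le C\tau^{-\gamma/32}\exp\big(|y-y_\infty|^2/8\tau\big),\qquad\tau=\tau_\infty-t',
\]
for some $y_\infty$ and $\tau_\infty>0$. The same representation now yields $|w(y,t')|\le C(y,t')a^{-\gamma/32}$, and again $w=0$.

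Both cases are impossible, which proves the claim. Thus $\alpha=0$ for $t<t_0$, and by \eqref{P} the flow is regular and flat there. Lemma \ref{speed} with $r\to\infty$ shows that it is regular and flat for all $t<t_*$. By Lemma \ref{ancient}(b), for large $j$ we have $|A|\le1$ on $M^j$ in $B_3\times[t_*-1,t_*]$. Interior estimates then give $A\to0$ uniformly on $M^j_{t_*}\cap B_2$. This contradicts Lemma \ref{ancient}(a) and completes the induction on $m$.
\end{proof}

Theorem \ref{regular} also holds in a closed Riemannian manifold. Embed it isometrically in $\R^N$, and let $A$ and $H$ refer to $\R^N$. The flows $M^j$ then have normal velocity $H+f_j$ with $|f_j|\le C/\lambda_j$. The area bounds, the monotonicity formula, compactness and interior estimates hold with errors that vanish as $j\to\infty$, and the limits are Euclidean Brakke flows (see \cite{Wh}). Beyond these facts, we used the evolution of $M^j$ only in \eqref{transport}, \eqref{move} and \eqref{virial}, where now $\xi=\phi+f_j$. Each extra term is at most $C\sup|f_j|$ times an integral of $1+|A|$, taken over a fixed compact set or against a rapidly decaying weight, so it tends to $0$. All other arguments concern single slices or limit flows.

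\begin{proof}[Proof of Theorems \ref{main} and \ref{dichotomy}]
Suppose that no singularity model at $x_0$ is a nonflat steady soliton, and take any tangent flow at $(x_0,T)$. By Lemma \ref{planar} and Theorem \ref{regular}, all its points with $t<0$ are regular. So it is a smooth shrinker, and the convergence is smooth. If it were flat, then $(0,0)$ would be planar, hence regular. The curvature of $M_t$ would then be bounded near $(x_0,T)$, which is false. This proves Theorem \ref{dichotomy}, and Theorem \ref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{typeII}]
Suppose that no singularity model at $x_0$ is a nonflat steady soliton. Choose points $(x_j,t_j)\to(x_0,T)$ with $(T-t_j)|A|^2\to\infty$, and dilate about $(x_0,T)$ by $(|x_j-x_0|+\sqrt{T-t_j})^{-1}$. The chosen points converge to a point $X\ne(0,0)$ of a tangent flow, and $X$ is not regular. By Theorem \ref{dichotomy}, $X=(x,0)$ with $x\neq0$.

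A tangent flow at $X$ is invariant under translation along $x$ \cite{Wh}. By Lemma \ref{planar} and Theorem \ref{regular}, it is a singularity model $\Gamma\times\R$. It is not flat, since $X$ is not regular. Each component of a shrinking curve lies in a plane, and the properly immersed ones are lines or closed curves \cite{AL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symplectic}]
By \cite{CL,Wa1}, the cosine $u$ of the K\"ahler angle has a positive lower bound on $[0,T)$, and on every smooth blow-up limit it satisfies $(\partial_t-\Delta)u\ge\frac12|H|^2u$. On a shrinker this reads
\[
\Delta u-\tfrac12x\cdot\nabla u\le-\tfrac12|H|^2u.
\]
Multiply by $\chi^2\rho/u$, where $\chi$ is a cutoff, and integrate. This gives $\frac12\int|H|^2\chi^2\rho\le\int|\nabla\chi|^2\rho$. Letting $\chi\to1$, we find $H=x^\perp=0$. A smooth cone is flat, so the model given by Theorem \ref{main} is a steady soliton.
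\end{proof}

\end{document}
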